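# Proof of the intermittent behaviour of the one-mode solution $N/2$ in the Fermi-Pasta-Ulam system

Claude

*Autonomous unpublished manuscript*

**Abstract.** The nonlinear evolution of a perturbed one-mode solution $N/2$ of the periodic Fermi-Pasta-Ulam-$\beta$ chain is studied analytically. The number $N$ of particles is large, and the ratio $\lambda$ of the energy density to its threshold value is fixed. For every $\lambda$, the motion is proved to follow the homoclinic orbits of the nonlinear Schrödinger equation up to times of order $N^4$, whereas one exchange of energy lasts a time of order $N^2$. Throughout this interval the mode recovers its energy, up to an arbitrarily small fraction, after every loss. For $\lambda\le1$ no loss occurs. For $1<\lambda\le4$ the losses are isolated pulses of explicit shape, at whose centre the mode keeps the fraction $(1-2/\sqrt\lambda)^2$ of the energy. In this range a random initial perturbation, as small as any power of $1/N$, produces at least of order $N/\ln N$ pulses with probability exponentially close to one.

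Keywords: Anharmonic lattices; Periodic solutions; Stability; Recurrence; Adiabatic invariants

## 1. Introduction

The chain studied by Fermi, Pasta and Ulam (FPU) [1] has a few exact solutions in which a single normal mode is excited. In the periodic $\beta$ model these one-mode solutions (OMS's) have index $N/4$, $N/3$, $N/2$, $2N/3$ or $3N/4$ [2]. Their linear stability has been widely studied. The threshold of the mode $N/2$ was obtained in [2–4], the other modes were treated for large $N$ in [5], and the time needed for the instability to appear was examined, with fixed ends, in [6].

Cafarella, Leo and Leo [7] followed the instability numerically, with computational errors as the only perturbation. In a wide range of energies above the threshold they found an intermittent behaviour: long quiet phases alternate with short pulses, in which the mode gives away energy and then takes it all back. They offered a tentative explanation based on a time-dependent Floquet multiplier.

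A natural framework for this phenomenon is the focusing nonlinear Schrödinger (NLS) equation, which formally governs narrow packets of high modes [8]. Its unstable plane wave has homoclinic orbits, the simplest being the Akhmediev breather [9–11]. Grinevich and Santini [12] described the recurrence of this breather within the NLS equation. Armaroli and Trillo [13] tested the NLS description of recurrent modulational instability numerically on the FPU-$\beta$ chain.

These works do not prove that the chain is intermittent. Error estimates for the NLS approximation exist for the FPU system [14] and, for Akhmediev breathers, in the Klein-Gordon equation [15]. They hold on the natural NLS time scale, here $t=O(N^2)$, which is the duration of a single pulse. A Gronwall estimate cannot be pushed beyond $t\sim N^2\ln N$, because the instability amplifies the error itself. In a related Klein-Gordon problem, a shadowing argument follows a homoclinic loop for a logarithmic number of turns [16].

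In this paper we prove the intermittent behaviour of the mode $N/2$, for the chain itself, up to times of order $N^4$. To our knowledge, no earlier theorem follows this instability through an unbounded number of pulses. Instead of comparing the motion with one NLS solution, we show that the Floquet discriminant of the NLS equation is an adiabatic invariant of the chain. This confines the motion near a level set made of homoclinic orbits.

Integrals of a nearby integrable system, the Toda chain, have been used in a similar spirit for packets of low modes [17–19]. The discriminant was used to monitor round-off effects in NLS computations in [20].

## 2. The FPU system

The Hamiltonian is

$$H=\sum_{j=1}^N\Big[\frac{p_j^2}{2}+\frac{(q_{j+1}-q_j)^2}{2}+\frac{\mu}{4}(q_{j+1}-q_j)^4\Big],\qquad q_{N+1}=q_1,$$

with $\mu>0$, $N$ even and zero total momentum. We put $\epsilon=H/N$, $\beta=\epsilon\mu$ and $h=2\pi/N$.

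The modes are labelled $N/2+m$, with $|m|<N/2$. Their frequencies are $\omega_m=2\cos(hm/2)$, and we set $d_m=\sqrt{\omega_m/2}$. Let $u_j=(-1)^j(q_{j+1}-q_j)$ and $\hat u_m=N^{-1}\sum_ju_je^{-ihmj}$. The equations of motion read $\ddot{\hat u}_m=-\omega_m^2\big(\hat u_m+\mu\widehat{(u^3)}_m\big)$. We introduce the amplitudes

$$z_m=\frac{\sqrt{6\mu}}{2hd_m}\Big(\hat u_m-\frac{i}{\omega_m}\dot{\hat u}_m\Big)$$

and identify $z$ with the function $\sum_mz_me^{imx}$ on $\mathbb R/2\pi\mathbb Z$. Let $D$ multiply $z_m$ by $d_m$, and let $\langle\cdot\rangle$ be the average over the points $x=hj$. Substitution gives

$$\dot z_m=i\frac{\partial\mathcal H}{\partial\bar z_m},\qquad \mathcal H=H_2+h^2H_4,\qquad H_2=\sum_m\omega_m|z_m|^2,\qquad H_4=\frac1{24}\big\langle(Dz+D\bar z)^4\big\rangle, \tag{1}$$

with $\beta=h^2\mathcal H/6$. We use the Sobolev norms $\|z\|_k^2=\sum(1+m^2)^k|z_m|^2$ and the quantities

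$$e_m(t)=\omega_m|z_m(t)|^2/\mathcal H .$$

Thus $e_0$ is the harmonic energy of the mode $N/2$ divided by the total energy, and $e_m+e_{-m}$ is the same ratio for the pair $N/2\pm m$.

## 3. The one-mode solution $N/2$ and the homoclinic set

The OMS $N/2$, started at rest, is the solution of (1) whose initial datum is a constant, $z(0)=a>0$. To leading order its linear threshold is $\beta_t=\pi^2/3N^2=h^2/12$ [2,4]. Since $\beta/\beta_t=2\mathcal H=4a^2+O(h^2)$, we take as fixed parameter

$$\lambda=4a^2 .$$

In the slow time $\tau=h^2t/4=\pi^2t/N^2$, the formal limit equation for $e^{-2it}z$ is

$$\psi_\tau=i\psi_{xx}+2i|\psi|^2\psi . \tag{2}$$

It is the compatibility condition [21] of $\varphi_x=U\varphi$ and $\varphi_\tau=V\varphi$, where, with $\sigma_3=\mathrm{diag}(1,-1)$,

$$U=-i\zeta\sigma_3+Q,\qquad Q=\begin{pmatrix}0&\psi\\-\bar\psi&0\end{pmatrix},\qquad V=2\zeta U+i\sigma_3\big(|\psi|^2+Q_x\big).$$

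We recall the Darboux transformation [11,22]. Let $\varphi\neq0$ solve $\varphi_x=U\varphi$ at $\zeta=ib$, $b>0$, and let $\Pi$ be the orthogonal projection on the line $\mathbb C\varphi$. Put

$$\tilde\psi=\psi+4b\,\Pi_{12},\qquad G(\zeta)=\zeta+ib-2ib\,\Pi . \tag{3}$$

Then $G_x+GU=\tilde UG$ for every $\zeta$. If moreover $\psi$ solves (2) and $\varphi_\tau=V\varphi$, then $G_\tau+GV=\tilde VG$ and $\tilde\psi$ solves (2). The line orthogonal to $\varphi$ is the range of $G(ib)$, so it is spanned by a solution of the transformed system. The transformation of $\tilde\psi$ with this line gives back $\psi$.

Consider the plane wave $ae^{i(2a^2\tau+\theta)}$. For each integer $1\le j<2a$ put $b_j=\sqrt{a^2-j^2/4}$. The solutions of the linear systems at $\zeta=ib_j$ are

$$\varphi_j=e^{i(a^2\tau+\theta/2)\sigma_3}\exp\big[(x+2ib_j\tau)U_j\big]\varphi_j^0,\qquad U_j=\begin{pmatrix}b_j&a\\-a&-b_j\end{pmatrix}, \tag{4}$$

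and $U_j$ has eigenvalues $\pm ij/2$. Choose distinct indices $j$ in any order, possibly none, and vectors $\varphi^0_j\ne0$. Apply (3) successively, each time with $\varphi_j$ multiplied by the previous matrices $G(ib_j)$, which are invertible. We call the resulting solutions of (2) *homoclinic solutions*, and we denote by $\Gamma\subset H^1$ the set of their values.

A homoclinic solution $\Psi$ is $e^{i(2a^2\tau+\theta)}$ times a smooth function of the lines $\mathbb C\exp[(x+2ib_j\tau)U_j]\varphi_j^0\in\mathbb{CP}^1$, which are $2\pi$-periodic in $x$. Hence $\Gamma$ is compact and invariant. As $\tau\to\pm\infty$ each line tends to an eigenline of $U_j$, so $e^{-2ia^2\tau}\Psi$ tends in $C^1$ to a constant.

Let $M(x,\zeta)$ be the transfer matrix of $\varphi_x=U\varphi$ from $x$ to $x+2\pi$. The *discriminant* $\Delta(\zeta;\psi)=\operatorname{tr}M$ does not depend on $x$. It is continuous under uniform convergence of $\psi$ and unchanged by constant phase factors. For $\psi=a$ it equals

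$$\Delta_a(\zeta)=2\cos2\pi\kappa,\qquad\kappa^2=\zeta^2+a^2 .$$

A periodic $G$ conjugates $M$, so $\Delta=\Delta_a$ on $\Gamma$. The limiting constants therefore have modulus $a$, and the conservation laws of (2) give

$$\|\Psi\|_0=a,\qquad\|\Psi_x\|_0^2-\frac1{2\pi}\int_0^{2\pi}|\Psi|^4dx=-a^4\qquad(\Psi\in\Gamma). \tag{5}$$

For $\lambda\le1$, $\Gamma$ is the circle of the constants $ae^{i\theta}$.

For $1<\lambda\le4$ only $j=1$ occurs. Put $\cos\vartheta=\lambda^{-1/2}$, so that $b_1=a\sin\vartheta$. The eigenvectors of $U_1$ are $(1,\pm ie^{\pm i\vartheta})$. If $\varphi_1^0$ is an eigenvector, (3) gives a plane wave. Otherwise it gives the Akhmediev breather [9]

$$\Psi=ae^{i(2a^2\tau+\theta)}\Big[\frac{2\cos\vartheta\,\cosh(s+i\vartheta)}{\cosh s-\sin\vartheta\cos(x-x_0)}-1\Big],\qquad s=\sqrt{\lambda-1}\,(\tau-\tau_0).$$

Expanding the Poisson kernel, and using $|\cosh(s+i\vartheta)|^2=\sinh^2s+1/\lambda$, we obtain its known spectrum $|\Psi_m|^2=a^2f_m(s)$:

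$$f_0(s)=1-\frac4\lambda\Big(\frac{\cosh s}{\sqrt{\sinh^2s+1/\lambda}}-1\Big),\qquad f_m(s)=\frac4\lambda\Big(\frac{\sqrt{1-1/\lambda}}{\cosh s+\sqrt{\sinh^2s+1/\lambda}}\Big)^{2|m|}\quad(m\ne0). \tag{6}$$

The function $f_0$ increases strictly with $|s|$, from $f_0(0)=(1-2/\sqrt\lambda)^2$ to $f_0(\infty)=1$.

## 4. Results for the case $N/2$

We call a solution of (1) *$c$-admissible* if $N\ge1/c$ and $\|z(0)-a\|_1\le c$. All the modes may be perturbed, no symmetry is imposed, and the perturbation may be arbitrarily small. The constants below do not depend on $N$.

**Theorem 1 (recovery of the energy).** *Let $\lambda>0$ and $\eta>0$.*

*a) For every $L>0$ there is $c>0$ with the following property. For every $c$-admissible solution and every $t_0\in[0,cN^4]$, there is a homoclinic solution $\Psi$ such that*

$$\big\|e^{-2it}z(t)-\Psi(\cdot,\pi^2t/N^2)\big\|_1\le\eta\qquad\text{for }|t-t_0|\le LN^2 .$$

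*b) There are $L,c>0$ such that every $c$-admissible solution satisfies*

$$\frac1{LN^2}\int_{t_0}^{t_0+LN^2}e_0(t)\,dt\ge1-\eta\qquad\text{for all }t_0\in[0,cN^4].$$

*c) If $\lambda\le1$, there is $c>0$ such that every $c$-admissible solution has $e_0\ge1-\eta$ on $[0,cN^4]$.*

**Theorem 2 (shape of the pulses).** *Let $1<\lambda\le4$ and $\eta,L>0$. There is $c>0$ with the following property. To every $c$-admissible solution corresponds a finite, possibly empty, set of times $\mathcal T$, any two of them more than $LN^2$ apart, such that*

$$\sum_m\Big|e_m(t)-f_m\Big(\frac{\pi^2\sqrt{\lambda-1}}{N^2}\operatorname{dist}(t,\mathcal T)\Big)\Big|\le\eta\qquad\text{for }0\le t\le cN^4 . \tag{7}$$

The unperturbed OMS has no pulses, so their occurrence cannot be asserted for every datum. It holds for almost all of them, in the following sense.

**Theorem 3 (repetition of the pulses).** *Let $\lambda>1$. There are $\eta_0,c_0,C_0>0$, depending only on $\lambda$, with the following property. Let $c\le c_0$, $N\ge1/c$ and $0<\delta\le1/2$. Let $z(0)$ be random, supported in $\|z-a\|_1\le c$, with density at most $\delta^{-2N}$ with respect to Lebesgue measure on $\mathbb C^{N-1}$. Then, with probability at least $1-e^{-N}$, every subinterval of $[0,cN^4]$ of length $C_0N^3\ln(1/\delta)$ contains a time at which $e_0\le1-\eta_0$.*

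*If $\lambda\le4$ and (7) holds with $\eta\le\eta_0/2$, every such subinterval also contains a point of $\mathcal T$.*

For example, let $z(0)$ be uniformly distributed in the ball $\|z-a\|_1\le N^{-K}$, with any fixed $K>0$. This ball contains a polydisc of radius $N^{-K-3/2}$, so we can take $\delta=N^{-K-3/2}$. For large $N$ the number of losses and recoveries is then at least a constant times $N/\ln N$.

## 5. The adiabatic invariants

In this section all estimates hold on a fixed ball of the norm $\|\cdot\|_1$, for $N$ large. The letter $C$ denotes constants independent of $N$. We write $X_g=i\partial g/\partial\bar z$ and $\{f,g\}=df[X_g]$.

For signs $s_i=\pm1$ and indices $m_i$, let $z^{\mathbf s}_{\mathbf m}=\prod_iz_{m_i}^{s_i}$, where $z^+=z$ and $z^-=\bar z$. Put $\mathbf s\cdot\mathbf m=\sum s_im_i$ and $\mathbf s\cdot\omega=\sum s_i\omega_{m_i}$. Then $\{z^{\mathbf s}_{\mathbf m},H_2\}=i(\mathbf s\cdot\omega)z^{\mathbf s}_{\mathbf m}$, and

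$$H_4=\frac1{24}\sum_{\mathbf s\cdot\mathbf m\equiv0}d_{m_1}d_{m_2}d_{m_3}d_{m_4}\,z^{\mathbf s}_{\mathbf m}=Z+\tilde Z .$$

Congruences are modulo $N$. The part $Z=\frac14\langle|Dz|^4\rangle$ collects the terms with $\sum s_i=0$.

The terms of $\tilde Z$ are nonresonant for each $N$ [23], but their denominators can be as small as $N^{-3}$. We need the following uniform bound.

**Lemma 1.** *For the terms of $\tilde Z$, one has $d_{m_1}d_{m_2}d_{m_3}d_{m_4}/|\mathbf s\cdot\omega|\le C/\max_i\omega_{m_i}$.*

*Proof.* This is obvious when all signs agree. Otherwise we may assume $\mathbf s=(+,+,+,-)$. Write $\omega_i$ for $\omega_{m_i}=2|\sin x_i|$, where $x_i=(\pi+hm_i)/2$, and suppose $\omega_1\ge\omega_2,\omega_3$. Since $x_4=x_1+x_2+x_3$ modulo $\pi$, we have $\omega_4\le\omega_1+|\cos x_1|(\omega_2+\omega_3)$. Hence $\omega_4\le3\omega_1$ and

$$\mathbf s\cdot\omega\ge(1-|\cos x_1|)(\omega_2+\omega_3)\ge\omega_1^2(\omega_2+\omega_3)/8 .$$

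The numerator is $\frac14\sqrt{\omega_1\omega_2\omega_3\omega_4}\le\sqrt3\,\omega_1(\omega_2+\omega_3)/8$. The ratio is therefore at most $\sqrt3/\omega_1$. ∎

We have $\omega_m\ge\sqrt2$ for $|m|\le N/4$, and $\omega_m\ge4(N/2-|m|)/N$ for all $m$. Thus $\sum(1+m^2)^{-1}\omega_m^{-2}\le C$, and the Cauchy-Schwarz inequality gives

$$\sum_m|z_m|/\omega_m\le C\|z\|_1 . \tag{8}$$

Let $\chi$ be obtained from $\tilde Z$ by dividing each coefficient by $i\,\mathbf s\cdot\omega$, so that $\{H_2,\chi\}=-\tilde Z$. The fields $X_\chi$, $X_Z$, $X_{\tilde Z}$ come from trilinear maps which are bounded in $\|\cdot\|_1$ uniformly in $N$. Indeed, the output index satisfies $|m|\le|m_1|+|m_2|+|m_3|$. In Young's inequality we place in $\ell^2$ the factor that receives the Sobolev weight, and the other two in $\ell^1$. One of these two absorbs the coefficient, by Lemma 1 and (8).

Let $\Phi^r$ be the flow of $X_\chi$, and define $w$ by $z=\Phi^{h^2}(w)$. This transformation is canonical, and $\|z-w\|_1\le Ch^2$. Taylor's formula gives the new Hamiltonian

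$$H_2+h^2Z+h^4R,\qquad R=\int_0^1\{Z+r\tilde Z,\chi\}\circ\Phi^{rh^2}dr . \tag{9}$$

By the trilinear bounds, $R$, $X_R$ and the differential of $X_R$ are bounded. Moreover $\|X_R-X_{R_6}\|_1\le Ch^2$, where $R_6=\{Z+\tilde Z/2,\chi\}$.

Define

$$\nu_m=\frac{4(2-\omega_m)}{h^2}=\frac{16}{h^2}\sin^2\frac{hm}4,\qquad I=\|w\|_0^2,\qquad J=\sum_m\nu_m|w_m|^2-4Z(w).$$

Then $m^2/2\le\nu_m\le m^2$, and the Hamiltonian (9) equals $2I-h^2J/4+h^4R$.

**Lemma 2.** *There are $B,c_1>0$ such that, for $N$ large, $\|z(0)-a\|_1\le1$ and $|t|\le c_1N^4$,*

$$\|w(t)\|_1\le B,\qquad h^{-2}|I(t)-I(0)|+|J(t)-J(0)|\le C(h^2+h^4|t|). \tag{10}$$

*Proof.* We first prove the second estimate for as long as $w$ stays in a fixed ball. Since $I$ commutes with $H_2$ and $Z$,

$$\dot I=h^4\{I,R_6\}+O(h^6).$$

The bracket is a sum of sextic terms $r_{\mathbf s\mathbf m}w^{\mathbf s}_{\mathbf m}$ with $\sum s_i\ne0$ and $\mathbf s\cdot\mathbf m\equiv0$. List first the three factors coming from $\chi$. They determine the contracted index, and Lemma 1 gives $|r_{\mathbf s\mathbf m}|\le C/\omega_{m_i}$ for each of $i=1,2,3$.

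Call an index *far* if $|m|>N/20$. The far part of $w$ has $\ell^2$ norm $O(h)$. In the terms with at least two far indices, place two far factors in $\ell^2$ and the other four in $\ell^1$. One of the first three factors is among these four, and it absorbs the coefficient by (8). These terms add up to $O(h^2)$.

In each remaining term five indices have $|m_i|\le N/20$, so the sixth has $|m_i|\le N/4$. The coefficients are then bounded. Since $2-\omega_m\le\pi^2m^2/N^2$ and $|\sum s_i|\ge2$,

$$|\mathbf s\cdot\omega|\ge4-\pi^2\Big(\frac5{400}+\frac1{16}\Big)>3 .$$

Let $K$ be the sum of these terms, each divided by $i\,\mathbf s\cdot\omega$. Then $K$ and its differential are bounded, and $\dot K=\{I,R_6\}+O(h^2)$. Hence $I-h^4K$ has time derivative $O(h^6)$. This proves the estimate for $I$. The estimate for $J$ follows from the conservation of (9).

Finally, $4Z\le I\,(\sum|w_m|)^2\le CI^{3/2}\|w\|_1$. So the inequalities $I\le I(0)+1$ and $J\le J(0)+1$ imply $\|w\|_1\le B$, with $B$ depending only on $a$. Apply the estimates just proved on the ball of radius $2B$, and take $c_1$ small. By continuity, $w$ cannot leave the ball of radius $B$ for $|t|\le c_1N^4$. ∎

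In the slow time, the equation for $w$ is

$$w_\tau=\frac{8i}{h^2}w-i\nu w+iF(w)+4h^2X_R(w), \tag{11}$$

where $\nu$ multiplies $w_m$ by $\nu_m$ and

$$F(w)_m=2d_m\sum_{m_1-m_2+m_3\equiv m}(Dw)_{m_1}\overline{(Dw)_{m_2}}(Dw)_{m_3}.$$

From now on we put $\psi=e^{-2it}w$ for a solution of the chain. Let $S$ be the Fourier multiplier $-ig(m)$, with $g(m)=(m^2-\nu_m)/m$ and $g(0)=0$. Since $g$ is odd, $S$ commutes with complex conjugation. Equation (11) becomes

$$\psi_\tau=i\psi_{xx}+2i|\psi|^2\psi+i(S\psi)_x+\mathcal R,\qquad\|\mathcal R\|_{-2}\le Ch^2 . \tag{12}$$

To check the bound we must estimate $F(\psi)-2|\psi|^2\psi$. There are three contributions.

- Both functions are bounded in $L^2$, so the output modes $|m|>N/4$ contribute $O(h^2)$ to $\|\cdot\|_{-2}$.
- For $|m|\le N/4$, a term with $m_1-m_2+m_3=m\pm N$ has two indices larger than $N/8$ in modulus. Such terms add up to $O(h^2)$ uniformly in $m$, hence also in $\|\cdot\|_{-2}$.
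- Since $0\le1-d_m\le h^2m^2/8$, we have $\|(1-D)\psi\|_{-1}\le Ch^2$. Multiplication by an $H^1$ function is bounded on $H^{-1}$. So all the factors $d$ can be replaced by $1$ with error $O(h^2)$.

The term $(S\psi)_x$ is of order $h^2\psi_{xxxx}$, while only one derivative of $\psi$ is controlled. Its effect on the discriminant is nevertheless $O(h^2)$, because of a cancellation.

**Lemma 3.** *Under the hypotheses of Lemma 2, for every $\zeta\in\mathbb C$ one has $\big|\frac{d}{d\tau}\Delta(\zeta;\psi)\big|\le C(\zeta)h^2$.*

*Proof.* The matrix $M$ is periodic in $x$ and satisfies $M_x=[U,M]$. Hence $\|M\|_2\le C(\zeta)$. With $M_d=M_{11}-M_{22}$, we have

$$\partial_xM_{12}=-2i\zeta M_{12}-\psi M_d,\qquad\partial_xM_{21}=2i\zeta M_{21}-\bar\psi M_d .$$

Variation of constants gives

$$\Delta_\tau=\int_0^{2\pi}\operatorname{tr}(MU_\tau)\,dx=\int_0^{2\pi}(M_{21}\psi_\tau-M_{12}\bar\psi_\tau)\,dx .$$

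The NLS terms of (12) contribute $\int\operatorname{tr}\big(M(V_x-[U,V])\big)dx=0$. The term $\mathcal R$ contributes $O(h^2)$. After an integration by parts, the remaining term contributes

$$2\zeta\int(M_{21}S\psi-M_{12}S\bar\psi)\,dx+i\int M_d\,(\bar\psi S\psi+\psi S\bar\psi)\,dx . \tag{13}$$

Now $g(m)=h^{-1}\gamma(hm)$, where $\gamma(y)=y-16y^{-1}\sin^2(y/4)$ satisfies $\gamma(0)=0$ and $|\gamma'(y)|\le Cy^2$ on $[-\pi,\pi]$. Thus $\|S\psi\|_{-2}\le Ch^2\|\psi\|_1$, which bounds the first integral in (13).

The modulus of the second integral is at most

$$2\pi\sum_{m,l}|(M_d)_{l-m}|\,|g(m)-g(l)|\,|\psi_m||\psi_l| .$$

Here

$$|g(m)-g(l)|\le Ch^2|m-l|(m^2+l^2)\le Ch^2\big[(m-l)^2(|m|+|l|)+2|m-l||m||l|\big].$$

By Young's inequality the sum is at most $Ch^2\|M_d\|_2\|\psi\|_1^2$. ∎

## 6. The level set of the discriminant

The description of NLS level sets by Darboux transformations is developed in [11]. We need to know that the level set of the plane wave contains nothing besides $\Gamma$, and we include a proof. Its first step adapts the classical argument of Hochstadt [24].

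**Lemma 4.** *If $\psi\in H^1$ and $\Delta(\cdot\,;\psi)=\Delta_a$, then $\psi\in\Gamma$.*

*Proof.* Put $M^0=M-\Delta/2$, so that $\det M^0=\sin^22\pi\kappa$. Let $k$ be the number of indices $1\le j<2a$ for which $M^0(ib_j)\ne0$. This condition does not depend on $x$.

Suppose first that $k=0$, and consider

$$W=\frac{\kappa}{\sin2\pi\kappa}\,M^0 .$$

The nonreal zeros of the entire function $\kappa^{-1}\sin2\pi\kappa$ are the points $\pm ib_j$, and they are simple. The matrix $M^0$ vanishes at all of them, because $\overline{M(\bar\zeta)}$ is similar to $M(\zeta)$. For real $\zeta$ we have $M\in SU(2)$, so the operator norm of $M^0$ is $|\sin2\pi\kappa|$, and $W$ has no real poles. Hence $W$ is entire.

The norm of $M$ is at most $e^{2\pi|\operatorname{Im}\zeta|}$. Therefore $W=O(|\zeta|)$ on the circles $|\zeta|=l+1/4$, with $l$ a large integer, and $W$ is a polynomial of degree at most one. For real $\zeta\to\infty$, the Riemann-Lebesgue lemma gives $M=e^{-2\pi i\zeta\sigma_3}+o(1)$. Thus $W=-i\zeta\sigma_3+W_0(x)$.

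The terms of order $\zeta$ in $W_x=[U,W]$ give $W_0=Q+y(x)\sigma_3$ for some scalar $y$. Then

$$\zeta^2+a^2=\det W=\zeta^2+2iy\zeta-y^2+|\psi|^2 ,$$

so $y=0$ and $|\psi|=a$. Hence $W=U$ and $U_x=[U,U]=0$, so that $\psi$ is a constant of modulus $a$.

Suppose now that $M^0(ib)\ne0$ for some $b=b_j$. Since $\Delta(ib)=\pm2$, this matrix is nilpotent. Its kernel is spanned by a periodic or antiperiodic solution $\varphi$. Apply (3) with this $\varphi$. Then $\tilde\psi\in H^1$ is periodic, and $\tilde M=GMG^{-1}$ has the same trace as $M$. At $x=0$, in an orthonormal basis whose first vector is parallel to $\varphi$,

$$M^0=\begin{pmatrix}\alpha_1&\alpha_2\\ \alpha_3&-\alpha_1\end{pmatrix},\qquad\tilde M^0=\begin{pmatrix}\alpha_1&\frac{\zeta-ib}{\zeta+ib}\alpha_2\\[2pt] \frac{\zeta+ib}{\zeta-ib}\alpha_3&-\alpha_1\end{pmatrix}.$$

At $\zeta=ib$ the functions $\alpha_1,\alpha_3$ vanish and $\alpha_2$ does not. Since $\alpha_1^2+\alpha_2\alpha_3=-\sin^22\pi\kappa$ has a double zero there, $\alpha_3$ vanishes at least to second order. Hence $\tilde M^0(ib)=0$. At the other points $ib_l$ the matrix $G$ is invertible, so $k$ has decreased by one.

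After $k$ steps, at distinct points, we reach a constant of modulus $a$. Reversing the steps expresses $\psi$ as an iterated Darboux transform of this constant. The solution used at each step is the image of a solution (4) at $\tau=0$, because the previous matrices $G$ are invertible at that point. So $\psi\in\Gamma$. ∎

## 7. The recovery of the energy and the shape of the pulses

**Lemma 5.** *Consider a sequence of solutions of (1) with $N\to\infty$ and $\|z(0)-a\|_1\to0$, and a sequence of times $t_*=o(N^4)$. Put $\tau_*=\pi^2t_*/N^2$. Then a subsequence of $\psi(\cdot,\tau_*+\tau)$ converges in $H^1$, locally uniformly in $\tau$, to a homoclinic solution.*

*Proof.* By Lemma 2 and (11), $\psi$ is bounded in $H^1$ and $\psi_\tau$ is bounded in $H^{-1}$. By Ascoli's theorem a subsequence converges in $H^{3/4}$, hence uniformly in $x$, on bounded intervals of $\tau$. The limit $\Psi$ is bounded in $H^1$, and it solves (2) by (12).

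By Lemma 3, the change of $\Delta(\zeta;\psi)$ between $t=0$ and $t=t_*$ is $O(h^4t_*)$, which tends to zero. So $\Delta(\cdot\,;\Psi(\cdot,0))=\Delta_a$, and $\Psi(\cdot,0)\in\Gamma$ by Lemma 4. Bounded solutions of (2) are determined by their initial data, by Duhamel's formula and Gronwall's inequality in $L^2$. Thus $\Psi$ is a homoclinic solution.

It remains to prove convergence in $H^1$. It suffices to do so along an arbitrary convergent sequence of values of $\tau$. By (10), $J(\psi)\to-a^4$. By uniform convergence, $4Z(\psi)=\langle|D\psi|^4\rangle\to(2\pi)^{-1}\int|\Psi|^4dx$. Comparison with (5) gives

$$\sum\nu_m|\psi_m|^2\to\sum m^2|\Psi_m|^2 .$$

Together with termwise convergence, this shows that $\sqrt{\nu_m}\,\psi_m\to|m|\Psi_m$ in $\ell^2$. The ratio $m^2/\nu_m$ is bounded and tends to $1$ for each $m\ne0$, so $\psi\to\Psi$ in $H^1$. ∎

Along this subsequence $\mathcal H\to2a^2$ and $\|z-w\|_1\to0$. Hence, locally uniformly in $\tau$,

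$$\sum_m\big|e_m-|\Psi_m|^2/a^2\big|\to0 . \tag{14}$$

*Proof of Theorem 1.* If a) were false, counterexamples with $c\to0$ would contradict Lemma 5. Statement c) follows in the same way from (14), because $\Gamma$ then consists of constants.

For b), consider the continuous function $\ell(\Psi)=1-|\Psi_0|^2/a^2\ge0$ on $\Gamma$. It tends to zero along every orbit. We claim that its average over $0\le\tau\le T$ tends to zero as $T\to\infty$, uniformly on $\Gamma$. Otherwise, a weak limit of orbit averages would be an invariant probability measure on the compact set $\Gamma$ for which $\ell$ has a positive integral. But invariance and dominated convergence force this integral to vanish.

Choose $L$ so that the average over $0\le\tau\le\pi^2L$ is at most $\eta/2$ on $\Gamma$. Counterexamples to b) with $c\to0$ would then contradict (14). ∎

*Proof of Theorem 2.* Call a time $t\in[-N^3,cN^4+N^3]$ a *dip* if $e_0(t)<(1+f_0(0))/2$ and $t$ minimizes $e_0$ on $[t-N^2,t+N^2]$. Let $\mathcal T$ be a maximal set of dips with mutual distances at least $N^2$.

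Take a sequence of $c$-admissible solutions with $c\to0$, and times $t_*\in[0,cN^4]\cup\mathcal T$. Pass to the subsequence of Lemma 5, and measure times from $t_*$ in the variable $\tau$. There are two cases.

If the limit is a plane wave, then $e_0\to1$ locally uniformly. All the dips move to infinite distance.

If the limit is an Akhmediev breather, then $e_m\to f_m(\sqrt{\lambda-1}\,(\tau-\tau_0))$ in the sense of (14). The only local minimum of $f_0$ is the strict one at $0$. So the dips which stay at bounded distance converge to $\tau_0$. At least one dip does so: this is $t_*$ itself if $t_*\in\mathcal T$, and otherwise a minimizer of $e_0$ on $|\tau-\tau_0|\le2\pi^2$. By maximality and separation, exactly one point of $\mathcal T$ converges to $\tau_0$, and all the others move to infinite distance.

In both cases the left side of (7), evaluated at $t_*$, tends to zero. Choosing $t_*\in[0,cN^4]$ where this side is largest proves (7) for small $c$. Choosing $t_*\in\mathcal T$ at an end of the smallest gap proves that the gaps exceed $LN^2$ for small $c$. ∎

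## 8. The repetition of the pulses

We now show that the states which remain near the OMS for a long time occupy a very small volume. Let $\mathcal N$ be the set of the $w=e^{i\theta}(a+v)$ with $v_0$ real and $\|v\|_1\le r$.

**Lemma 6.** *Let $\lambda>1$. There are $r,\sigma,C>0$ such that, for $N$ large and all $T>0$, the set $\Omega_T$ of the data whose orbit under (11) stays in $\mathcal N$ for $0\le\tau\le T$ has volume at most $C\pi^Ne^{-\sigma T/2}$.*

*Proof.* Insert $w=e^{i\theta}(a+v)$ in (11), with $\theta\in\mathbb R$. The condition that $v_0$ is real gives

$$\theta_\tau=\frac8{h^2}+\Theta,\qquad\Theta=\frac{\operatorname{Re}F(a+v)_0+4h^2\operatorname{Im}(e^{-i\theta}X_R)_0}{a+v_0},$$

$$v_\tau=-i\nu v+iF(a+v)-i\Theta\,(a+v)+4h^2e^{-i\theta}X_R=\mathcal Lv+\mathcal G(v,\theta).$$

Here $\mathcal L$ is the linearization at $v=0$ of the terms not containing $X_R$. The Lipschitz constant of $\mathcal G$ is $O(r+h^2)$ in $v$ and $O(h^2)$ in $\theta$. That of $\Theta$ is $O(1)$ in $v$ and $O(h^2)$ in $\theta$.

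Write $v=\xi+i\upsilon$, with real functions $\xi,\upsilon$. The equation $v_\tau=\mathcal Lv$ leaves $v_0$ constant, and for $m\ne0$ it reads

$$\xi_m'=A_m\upsilon_m,\qquad\upsilon_m'=-B_m\xi_m,\qquad A_m=\nu_m+2a^2(1-d_m^2),\qquad B_m=\nu_m+2a^2(1-3d_m^2).$$

Fix $m_0>\sqrt\lambda$ so that $m^2/4\le A_m,B_m\le2m^2$ for $|m|\ge m_0$. On these modes, the linear flow preserves $\sum(B_m|\xi_m|^2+A_m|\upsilon_m|^2)$, which is uniformly equivalent to $\|\cdot\|_1^2$.

On the modes $|m|<m_0$ we have $A_m=m^2+O(h^2)$ and $B_m=m^2-\lambda+O(h^2)$. We move the $O(h^2)$ terms into $\mathcal G$. What remains on these modes is a fixed matrix, with eigenvalues $\pm|m|\sqrt{\lambda-m^2}$.

The positive eigenvalues are semisimple, and they exist because $\lambda>1$. Let $\sigma$ be the smallest of them. Split $v=v^u+v^c$, where $v^u$ is the spectral component belonging to the positive eigenvalues. There are scalar products, with norm $|\cdot|$ uniformly equivalent to $\|\cdot\|_1$, for which

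$$(\mathcal Lv^u,v^u)\ge\sigma|v^u|^2,\qquad(\mathcal Lv^c,v^c)\le\frac\sigma8|v^c|^2 .$$

For two solutions $(v,\theta)$ and $(\tilde v,\tilde\theta)$ in $\mathcal N$, put

$$n_u=|v^u-\tilde v^u|,\qquad n_c=|v^c-\tilde v^c|+\alpha|\theta-\tilde\theta|,$$

with $0<\alpha<1$. Almost everywhere in $\tau$,

$$n_u'\ge\sigma n_u-\rho(n_u+n_c),\qquad n_c'\le\frac\sigma8n_c+\rho(n_u+n_c),\qquad\rho=C\Big(r+\alpha+\frac{h^2}\alpha\Big).$$

Choose $\alpha$ and $r<\min(1,a/2)$ small, and then $N$ large, so that $\rho\le\sigma/8$. Then

$$(n_u-n_c)'\ge\frac{3\sigma}4n_u-\frac{3\sigma}8n_c\ge\frac\sigma2(n_u-n_c).$$

If two points of $\Omega_T$ have the same $v^c$ and $\theta$, it follows that $n_u(0)\le e^{-\sigma T/2}n_u(T)\le Ce^{-\sigma T/2}$. So each section of $\Omega_T$ in the direction $v^u$ has measure at most $Ce^{-\sigma T/2}$.

The volume element is $(a+v_0)\,d\theta\,dv$. The splitting of the low modes does not depend on $N$, and each $v_m$ lies in the unit disc. Fubini's theorem completes the proof. ∎

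*Proof of Theorem 3.* The map from $z(0)$ to $w$ at a later time is canonical, so it preserves volume. By Lemma 6, for each integer $l\ge0$ with $lT\le\pi^2cN^2$, the probability that $w\in\Omega_T$ at $\tau=lT$ is at most

$$C\pi^N\delta^{-2N}e^{-\sigma T/2}.$$

Take $T=C_1N\ln(1/\delta)$. There are at most $CN^2$ values of $l$. If $C_1$ is large, the probability that any of these events occurs is at most $e^{-N}$. When none occurs, $w$ is outside $\mathcal N$ at some point of every subinterval of $[0,\pi^2cN^2]$ of length $2T$.

A point outside $\mathcal N$ has $H^1$ distance at least $r'$ from the circle $\{ae^{i\theta}\}$, where $r'>0$ depends only on $r$ and $a$. On the compact part of $\Gamma$ at distance at least $r'/2$ from this circle, (5) gives $|\Psi_0|^2/a^2\le1-2\eta_0$ for some $\eta_0>0$. By Lemma 5 and (14), if $c_0$ is small, then $e_0\le1-\eta_0$ whenever $w\notin\mathcal N$ and $0\le t\le cN^4$. This proves the first assertion.

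If (7) holds with $\eta\le\eta_0/2$, such a time lies within $CN^2$ of $\mathcal T$. The second assertion follows after enlarging $C_0$. ∎

## 9. Discussion

The proofs identify the mechanism of the intermittent behaviour. The mode recovers its energy because the discriminant is almost constant, and every orbit of its level set returns to the plane wave. It loses energy again because the plane wave is unstable and the flow preserves volume.

Formula (6) also accounts for the varying Floquet multiplier proposed in [7]. The amplitude $\sqrt{f_1}$ of the modes $N/2\pm1$ has logarithmic time derivative

$$-\frac{\pi^2\sqrt{\lambda-1}}{N^2}\,\frac{\sinh s}{\sqrt{\sinh^2s+1/\lambda}} ,$$

which passes from the linear growth rate to its opposite during each pulse.

The value $\lambda=4$ plays two roles. The minimum $(1-2/\sqrt\lambda)^2$ vanishes there, so the exchange of energy is complete. Beyond it the modes $N/2\pm2$ become unstable, and $\Gamma$ contains pulses of different shapes. For $\beta=0.005$, $\lambda=4$ corresponds to $N\approx51.3$. This agrees with [7], where an almost complete exchange was reported for $N=52$ and irregular curves for larger $N$.

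In [7] the recovery was also found to be incomplete for $N>52$. Theorem 1 b) shows that $\lambda=4$ is not a barrier to the recovery itself. For any fixed $\lambda$, the recovery becomes complete as $N$ grows and the perturbation decreases.

Since $\beta$ is of order $N^{-2}$, Theorem 1 excludes equipartition up to times of order $\beta^{-2}$. This is the power law found numerically in [25] for the equipartition time of the same mode at small energy density.

The results have the following limits.

- The constant $c$ comes from a compactness argument and is not explicit. The comparison with $N=52$ is therefore only a consistency check.
- The ratio $\lambda$ is fixed, so the limit $N\to\infty$ at fixed $\beta$ is not covered.
- The perturbation acts on the initial datum, whereas computational errors act at every step.
- The bound $N^3\ln(1/\delta)$ on the quiet phases is probably not optimal. The NLS theory [12] suggests $N^2$ times a logarithm.
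- The other four OMS's consist of two counter-propagating waves, and they are not treated here.

## 10. Conclusions

We have proved that, in a long FPU-$\beta$ chain, a slightly perturbed OMS $N/2$ follows the homoclinic orbits of the NLS plane wave up to times of order $N^4$. This exceeds the usual time of validity of the NLS approximation by a factor $N^2$.

On this time scale the linear threshold is also the nonlinear one. For $\lambda\le1$ the mode keeps its energy. For $\lambda>1$, with probability exponentially close to one, a random perturbation of size $N^{-K}$ makes it lose and recover energy a number of times that diverges with $N$. For $1<\lambda\le4$ the energies of all the modes are given, uniformly over the whole interval, by a train of the pulses (6).
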